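\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\Bd}{\partial}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\simtimes}{\mathbin{\widetilde{\times}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pf}{Pf}
\let\geq\geqslant
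\let\leq\leqslant

\begin{document}

\title[Deforming maps to branched coverings]{Deforming maps of 4-manifolds\\ to branched coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orientation-true, $\pi_1$-surjective map of degree $d\geq4$ between closed connected PL $4$-manifolds is homotopic to a simple branched covering, whose branch surface is non-singular for $d\geq5$ and nodal for $d=4$. As an application, we determine the branched covers of $\cs_m\RP^4\cs_n S^1\simtimes S^3$. We also prove that, whatever the target, nodes cannot always be avoided in degree $4$. Moreover, the symmetric square of a surface of genus $3$ is not a simple $4$-fold covering of $S^4$ branched over a non-singular surface. This answers a question of Iori and Piergallini.
\end{abstract}

\maketitle

\section{Introduction}

Every closed orientable PL $n$-manifold is a branched covering of $S^n$, by Alexander \cite{A}. In low dimensions much more is known. Edmonds \cite{E2,E3} proved that a $\pi_1$-surjective map between closed oriented $n$-manifolds is homotopic to a branched covering when $n=2$ or $3$ and the degree is at least $n$.

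In dimension $4$, results have been available for special targets. Piergallini \cite{P} and Iori--Piergallini \cite{IP} showed that each closed connected orientable PL $4$-manifold has, for each $d\geq4$, a simple $d$-fold branched covering $p$ onto $S^4$ whose branch set $B_p$ is as follows:
\begin{enumerate}
\item[(a)] if $d=4$, a locally flat PL surface whose only singularities are transverse double points (\emph{nodes});
\item[(b)] if $d\geq5$, a non-singular locally flat PL surface.
\end{enumerate}
Whether the fifth sheet is needed to get rid of the nodes was left open in \cite{IP}.

Piergallini--Zuddas \cite{PZ2} treated connected sums of complex projective planes, of copies of $S^2\times S^2$, and of copies of $S^1\times S^3$. Bais--Piergallini--Zuddas \cite{BPZ} proved that a closed connected non-orientable $X$ is a $d$-fold branched cover of $\RP^4$, for $d\geq4$, exactly when $d\equiv\langle w_1(X)^4,[X]\rangle\pmod2$, and of the twisted bundle $S^1\simtimes S^3$ exactly when $w_1(X)$ has an integral lift. They anticipated an algebraic criterion for the targets $\cs_m\RP^4\cs_nS^1\simtimes S^3$. More recently, the same authors \cite{BPZ2} settled the case of oriented targets having a handle decomposition without $1$- and $3$-handles, and showed that maps of degree at least $4$ to such targets are homotopic to branched coverings. In all these results the coverings can be taken simple and satisfying (a) or (b).

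\medskip

In this paper we remove all assumptions on the target, and we show that (a) cannot be improved.

Recall that a \emph{$d$-fold branched covering} is a non-degenerate PL map which is an ordinary $d$-fold covering away from a codimension two subpolyhedron of the target. It is \emph{simple} if all the meridians of the branch set have transpositions as monodromies. A map $f\colon X\to Y$ is \emph{orientation-true} if $f^*w_1(Y)=w_1(X)$. Such a map has a degree $d\geq0$, even when the manifolds are non-orientable (see Section \ref{sec:not}). Every branched covering is orientation-true, and it is the composition of a $\pi_1$-surjective branched covering and an ordinary one. So the following hypotheses are the natural ones.

\begin{thm}\label{A}
Let $f\colon X\to Y$ be an orientation-true, $\pi_1$-surjective map of degree $d\geq4$ between closed connected PL $4$-manifolds. Then $f$ is homotopic to a simple $d$-fold branched covering satisfying \textup{(a)} or \textup{(b)}.
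\end{thm}

The existence of these coverings is thus a question of homotopy theory. For the targets proposed in \cite{BPZ} the answer is the following.

\begin{thm}\label{B}
Let $Y$ be a connected sum of $m\geq0$ copies of $\RP^4$ and $n\geq0$ $S^3$-bundles over $S^1$, twisted or not. Let $x_i\in H^1(Y;\Z_2)$ be the non-zero class supported in the $i^{\text{th}}$ copy of $\RP^4$. Given a closed connected PL $4$-manifold $X$ and $d\geq4$, an epimorphism $\varphi\colon\pi_1(X)\to\pi_1(Y)$ is induced by a $d$-fold branched covering if and only if
\begin{equation}\label{eq:B}
\varphi^*w_1(Y)=w_1(X),\qquad \langle(\varphi^*x_i)^4,[X]\rangle\equiv d\pmod 2\quad(1\leq i\leq m).
\end{equation}
The covering can be taken simple and satisfying \textup{(a)} or \textup{(b)}. Moreover, $X$ is a branched cover of $Y$ if and only if \eqref{eq:B} holds for some $d$ and some epimorphism $\varphi$, after replacing $Y$ by a connected finite covering space (which is a connected sum of the same kind).
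\end{thm}

The two main theorems of \cite{BPZ} are contained in the case $m+n=1$. Our last theorem concerns the nodes. We write $\Sigma_g$ for the closed orientable surface of genus $g$ and $\Sym^2\Sigma_g$ for its symmetric square.

\begin{thm}\label{C}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every simple $4$-fold covering $\Sym^2\Sigma_g\to S^4$ satisfying \textup{(a)} has at least $2g-4$ nodes.
\item No simple $4$-fold covering $\Sigma_2\times\RP^2\to\RP^4$ has non-singular branch set, although $\langle w_1^4,[\Sigma_2\times\RP^2]\rangle=0$.
\item For every closed connected PL $4$-manifold $Y$ there is a map $f\colon X\to Y$ of degree $4$, as in Theorem \ref{A}, which is not homotopic to a simple covering with non-singular branch set.
\end{enumerate}
\end{thm}

By (i), the fifth sheet in \cite{IP} is necessary, and by (ii) the same is true over $\RP^4$. The bound $d\geq4$ in Theorem \ref{A} is also optimal (Example \ref{ex:sharp}). We make no claim about non-simple $4$-fold coverings with non-singular branch set.

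\medskip

To prove Theorem \ref{A} we deform $f$ over one layer of handles of $Y$ at a time. The last handle is dealt with by the extension theorem of Piergallini--Zuddas \cite{PZ1}, as in \cite{PZ2,BPZ,BPZ2}. That theorem requires a cobordism class to vanish. In \cite{BPZ} this is achieved for $\RP^4$ by a Montesinos move; we show that it can be achieved for any target, by comparison with an auxiliary covering of $Y$. Theorem \ref{C} is obtained from the cubic resolvent of a $4$-fold covering, that is, from a topological version of the trigonal construction of Recillas \cite{R}. The use of transfers and cup products to obstruct branched coverings goes back to Berstein--Edmonds \cite{BE1}.

\section{Notation and conventions}\label{sec:not}

Manifolds and branched coverings are PL. As the dimension never exceeds $4$, we pass to smooth structures whenever convenient, in particular for transversality. Simple coverings of $3$-manifolds are always branched over properly embedded $1$-manifolds. We denote by $b_i$ and $\beta_i$ the Betti numbers over $\R$ and $\Z_2$ respectively.

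Let $\cO_X$ be the orientation local system of a closed $4$-manifold $X$, and let $[X]\in H_4(X;\cO_X)$ be the fundamental class. We write $\int_Xx$ for $\langle x,[X]\rangle$. For an orientation-true map $f\colon X\to Y$ between closed connected $4$-manifolds we fix an isomorphism $\cO_X\cong f^*\cO_Y$ such that $f_*[X]=d\,[Y]$ with $d\geq0$. The integer $d$ is the \emph{degree} of $f$; it is the signed number of preimages of a regular value.

The \emph{transfer} $f_!$ is the map in cohomology Poincar\'e dual to $f_*$. It satisfies $\int_Yf_!(x)\,y=\int_Xx\,f^*(y)$. For a branched covering it is induced by the trace, the morphism of sheaves which sums over the fibers with local degrees as multiplicities.

\section{Modifying a map over a handle}\label{sec:handle}

Let $f\colon W\to V$ be an orientation-true map of compact connected $4$-manifolds with $f^{-1}(\Bd V)=\Bd W$, and fix $\cO_W\cong f^*\cO_V$. Let $C\subset V$ be a disjoint union of properly embedded oriented $k$-disks, with $0\leq k\leq3$. We say that $f$ is a \emph{product over $C$} if, for some tubular neighborhood $C\times D^{4-k}$, we have
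\[f^{-1}(C\times D^{4-k})=M\times D^{4-k}\quad\text{and}\quad f=g\times\id\ \text{ on this set},\]
where $M=f^{-1}(C)$ is a $k$-manifold and $g\colon M\to C$. If this holds on $\Bd W$, then by transversality it can be achieved by a homotopy relative to $\Bd W$. The isomorphism $\cO_W\cong f^*\cO_V$ orients $M$.

Since the components of $C$ are contractible, we can replace $g$ by any map $g'$ which agrees with $g$ on $\Bd M$ and sends each component of $M$ to the same disk as $g$. Indeed, the homotopy from $g\times\id$ to $g'\times\id$ extends to a homotopy of $f$, relative to $\Bd W$, which sends the complement of $M\times D^{4-k}$ to the complement of $C\times D^{4-k}$.

We also need to change $M$. The tool is a form of the classical argument of Hopf (see \cite{Ep}) and of Stallings' binding ties \cite{S}.

\begin{lemma}\label{lem:tube}
Let $f$ be a product over $C$. Let $y_0,y_1\in\Int M$ be distinct points lying over the same disk $C_i$, with opposite signs if $k=0$, and let $z\in\Bd D^{4-k}$. Suppose that $(y_0,z)$ and $(y_1,z)$ are joined by a path $\alpha$ in $W\setminus(M\times\Int D^{4-k})$ whose image is homotopic in $V\setminus C$, with fixed ends, to a path in $C_i\times\{z\}$. Then $f$ is homotopic relative to $\Bd W$ to a product over $C$, for which the preimage of $C$ is obtained from $M$ by oriented surgery on $\{y_0,y_1\}$.

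Such a path exists whenever $W\setminus M$ is connected and $\pi_1(W\setminus M)\to\pi_1(V\setminus C)$ is onto.
\end{lemma}

\begin{proof}
The last assertion is clear. We may assume that $z=(1,0,\dots,0)$ and that $\alpha$ is an embedded arc in $\Int W$. Prolong $\alpha$ along the diameters $\{y_j\}\times[-z,z]$. A thin neighborhood $N$ of the prolonged arc has coordinates $(t,u,v)\in[-2,2]\times D^k\times D^{3-k}$ in which, for $|t|\geq1/2$, the $D^{4-k}$-component of $f$ is
\begin{equation}\label{eq:model}
\varepsilon\,(1-t^2,v),
\end{equation}
and $M$ misses the middle part $N_0=\{|t|\leq1/2\}$. Indeed, the normal framings prescribed at the two ends extend along the arc. For $k\geq1$ this is arranged by reflecting a $u$-coordinate at one end if needed. For $k=0$ it follows from the assumption on the signs, because the image of $\alpha$ is null-homotopic.

Extend $f|_{N\setminus N_0}$ to a map $N\to\Int C_i\times D^{4-k}$ with second component \eqref{eq:model}. On $N_0$, this map and $f$ take values in $V\setminus C$, and by hypothesis they are homotopic there relative to $\{t=\pm1/2\}$. By homotopy extension we can therefore assume, without changing $M$, that $f$ has this form on all of $N$.

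Now replace $1-t^2$ by $1-t^2-2\rho(t)\eta(|u|)\eta(|v|)$. Here $\rho\geq0$ is supported in $(-2,2)$ and equals $1$ on $[-1,1]$, while the bump function $\eta$ decreases strictly from $1$ to $0$ on $[0,1/2]$ and vanishes afterwards. This is a homotopy relative to $\Bd N$. The new map is transverse to $C$, and the preimage in $N$ is $\{v=0,\ t^2=1-2\eta(|u|)\}$, which is a tube (empty if $k=0$). The new preimage is oriented by the same rule as $M$, so the surgery respects orientations.
\end{proof}

\section{Fillability of 3-dimensional coverings}\label{sec:fill}

Two simple $d$-fold coverings of a compact $3$-manifold $Q$ which agree over $\Bd Q$ are \emph{cobordant} if they are the ends of a simple $d$-fold covering of $Q\times[0,1]$ that has non-singular branch surface and is a product over $\Bd Q\times[0,1]$. Total spaces may be disconnected and branch surfaces may be non-orientable. As in \cite[Section 6]{BPZ}, the cobordism classes for $Q=S^3$ form a group $\Gamma_d$ under split union of labeled links. The inverse is the mirror image, and a class is zero exactly when the covering extends over $D^4$ with non-singular branch surface.

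We rely on three known results.

\begin{theorem}[{Berstein--Edmonds \cite[Corollary 6.3]{BE2}}]\label{thm:BE}
Let $M$ be a compact connected orientable $3$-manifold with connected boundary. Every simple covering $\Bd M\to S^2$ of degree $d\geq3$ extends to a simple covering $M\to D^3$.
\end{theorem}

\begin{theorem}[Piergallini--Zuddas]\label{thm:PZ}
Let $W$ be a compact connected orientable $4$-manifold with connected boundary, and let $u\colon\Bd W\to S^3$ be a simple covering of degree $d\geq4$ with $[u]=0$ in $\Gamma_d$. Then $u$ extends to a simple covering $W\to D^4$ satisfying \textup{(a)} or \textup{(b)}.
\end{theorem}

This is \cite[Theorem 1.2]{PZ1} when the labeled branch link bounds a labeled ribbon surface. That condition follows from $[u]=0$ by trading the local maxima of a bounding surface for bands \cite[Lemma 6.5]{BPZ}. The combined statement appears in \cite[Section 4]{BPZ2}.

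\begin{theorem}[{Bobtcheva--Piergallini \cite{BP}}]\label{thm:BP}
The labeled branch link of a simple covering of $S^3$ of degree $d\geq4$ can be transformed, by labeled isotopy and Montesinos moves, into the boundary of a labeled ribbon surface in $D^4$.
\end{theorem}

All we need to know about a Montesinos move is that it changes the covering over a $3$-ball, relative to the boundary, and that the preimage of this ball is a disjoint union of $3$-balls both before and after the move.

Suppose that the restrictions of two simple $d$-fold coverings $u_1,u_2$ of $S^3$ over balls $D_1,D_2$ are identified by an isomorphism covering an orientation-reversing homeomorphism $D_1\to D_2$. Removing the balls and gluing gives a covering $u_1\cs u_2$ of $S^3$, and
\begin{equation}\label{eq:sum}
[u_1\cs u_2]=[u_1]+[u_2].
\end{equation}
To see this, glue the coverings $u_i\times\id_{[0,1]}$ over $D_i\times\{1\}$. Then delete from the base a neighborhood of an arc that joins the two spheres at level $0$ and misses the branch surface. What is left is a cobordism from the split union to $u_1\cs u_2$.

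A \emph{standard ball} for a simple covering is a ball meeting the branch set in $d-1$ trivial parallel arcs labeled $(1\,2),\dots,(d-1\ d)$. Its preimage is a ball, and any two standard balls can be identified as above. Every connected simple covering of $S^3$ or $D^3$ has a standard ball in the interior. In fact, its monodromy group is transitive and generated by transpositions, hence it is $S_d$. So each transposition is the monodromy of some meridian, and we can take a neighborhood of $d-1$ suitable paths from the base point to the branch set.

\begin{lemma}\label{lem:spheres}
For $d\geq4$, every element of $\Gamma_d$ is represented by a covering $S^3\to S^3$.
\end{lemma}

\begin{proof}
The classes so represented form a subgroup $\Gamma'$, as we see by taking mirror images and sums along standard balls. This subgroup contains the class of any covering whose total space is a disjoint union of $3$-spheres. Indeed, adding a split unknot whose label involves two different components forms their connected sum, and does not change the class.

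Let a Montesinos move change $u$ into $u'$, by replacing $v$ with $v'$ over a ball. Then $u'=u\cs s$, where $s$ is the union of $v'$ and the mirror image of $v$. The total space of $s$ is a union of $3$-spheres, so $[u']-[u]\in\Gamma'$ by \eqref{eq:sum}. Theorem \ref{thm:BP} now gives $\Gamma'=\Gamma_d$.
\end{proof}

\begin{proposition}\label{prop:adjust}
Let $u\colon M\to D^3$ and $v\colon M^*\to D^3$ be simple coverings of degree $d\geq4$ which agree over $S^2$, with $M$ connected. Then there is a simple covering $u'\colon M\to D^3$ which equals $u$ on $\Bd M$ and is cobordant to $v$.
\end{proposition}

\begin{proof}
Let $u\cup v$ be the covering of $S^3$ having $u$ and $v$ over the two hemispheres. By Lemma \ref{lem:spheres} there is $s\colon S^3\to S^3$ with $[s]=-[u\cup v]$. Let $u'$ be the sum of $u$ and $s$ along standard balls. Its total space is $M\cs S^3$, which is $M$ relative to the boundary. By \eqref{eq:sum}, $u'\cup v$ extends over $D^4\cong D^3\times[0,1]$ with non-singular branch surface. This extension is the required cobordism.
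\end{proof}

\section{The resolvent of a 4-fold covering}\label{sec:res}

This section is used only for Theorem \ref{C}. Let $p\colon X\to Y$ be a simple $4$-fold covering between closed connected $4$-manifolds satisfying (a), with $\nu\geq0$ nodes. The two monodromies at a node commute, and they are distinct because $X$ is a manifold. So the local monodromy group $G_y$ at $y\in Y$ is conjugate to $1$, $\langle(1\,2)\rangle$ or $\langle(1\,2),(3\,4)\rangle$, the last case occurring at the nodes.

Let $\widetilde X\to Y$ be the $24$-fold branched covering of the orderings of the sheets. It is a manifold with an action of $S_4$, whose stabilizers are the groups $G_y$. Among its quotients are the following coverings of $Y$:
\begin{itemize}
\item $P$, of degree $12$, whose sheets are the ordered pairs $(i,j)$ of distinct sheets of $p$;
\item $r'\colon Z'\to Y$, of degree $6$, whose sheets are the unordered pairs $\{i,j\}$;
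\item the \emph{resolvent} $r\colon Z\to Y$, of degree $3$, whose sheets are the partitions $\{ij|kl\}$.
\end{itemize}
Both $P$ and $Z'$ are manifolds. The space $Z$ is a manifold except for one cone on $\RP^3$ over each node, so it satisfies Poincar\'e duality in characteristic zero. There are two projections $\pi_1,\pi_2\colon P\to X$ and a double branched covering $\kappa\colon P\to Z'$. Moreover $Z=Z'/\iota$, where $\iota$ sends a pair to its complement.

Local systems on $Y$ will be pulled back to these spaces without change of notation. For a cohomology class $a$ on $X$ put $a'=\kappa_!\pi_1^*a$. Then
\begin{equation}\label{eq:ids}
\kappa^*a'=\pi_1^*a+\pi_2^*a,\qquad \pi_{1!}\pi_2^*a=p^*p_!a-a,\qquad a'+\iota^*a'=r'^*p_!a.
\end{equation}
Indeed, in each identity both sides are induced by morphisms of sheaves on $Y$. These are determined by their restrictions to $Y\setminus B_p$, where they plainly agree.

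\begin{lemma}\label{lem:product}
Let $L_1,\dots,L_4$ be rank one local systems on $Y$ over a field $K$, with tensor product $\cO_Y\otimes K$. Let $a_i\in H^1(X;L_i)$ satisfy $p_!a_i=0$, and put
\[\Pf=p_!(a_1a_2)\,p_!(a_3a_4)-p_!(a_1a_3)\,p_!(a_2a_4)+p_!(a_1a_4)\,p_!(a_2a_3).\]
Then
\begin{equation}\label{eq:product}
\int_{Z'}a_1'a_2'a_3'a_4'=\int_Y\Pf-4\int_Xa_1a_2a_3a_4.
\end{equation}
If $K$ has characteristic zero, the products $a_i'a_j'$ are pulled back from unique classes $z_{ij}$ on $Z$. If in addition $\Pf=0$, then
\begin{equation}\label{eq:minus2}
\int_Zz_{12}\,z_{34}=-2\int_Xa_1a_2a_3a_4.
\end{equation}
\end{lemma}

\begin{proof}
For $I\subset\{2,3,4\}$, let $J$ be its complement in $\{1,2,3,4\}$. Let $a_I$ and $a_J$ be the corresponding ordered products, and let $\epsilon_I$ be the sign of the permutation $(J,I)$. By \eqref{eq:ids},
\begin{align*}
\int_{Z'}a_1'a_2'a_3'a_4'&=\int_P\pi_1^*a_1\prod_{i=2}^4(\pi_1^*a_i+\pi_2^*a_i)=\sum_I\epsilon_I\int_Xa_J\,(p^*p_!a_I-a_I)\\
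&=\sum_I\epsilon_I\int_Yp_!a_J\;p_!a_I-8\int_Xa_1a_2a_3a_4.
\end{align*}
The term with $I=\emptyset$ is $4\int_Xa_1a_2a_3a_4$, those with $|I|$ odd vanish, and those with $|I|=2$ add up to $\int_Y\Pf$. This proves \eqref{eq:product}.

By \eqref{eq:ids} we have $\iota^*a_i'=-a_i'$. So $a_i'a_j'$ is $\iota$-invariant, and in characteristic zero it descends to $Z$. Finally, \eqref{eq:minus2} holds because $Z'\to Z$ has degree $2$.
\end{proof}

Next we compare $X$ and $Z$ modulo $2$. The stalks at $y$ of the sheaves $p_*\Z_2$ and $r_*\Z_2$ consist of the $G_y$-invariant functions on the four sheets and on the three partitions respectively. The traces send a function to the sum of all its values. Let $\cE\subset p_*\Z_2$ and $\cF\subset r_*\Z_2$ be their kernels. Since $r$ has odd degree, $r_*\Z_2=\Z_2\oplus\cF$.

\begin{lemma}\label{lem:sheaves}
Let $\cI\subset\Z_2$ be the subsheaf whose stalks vanish exactly at the nodes. There are exact sequences of sheaves on $Y$
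\begin{equation}\label{eq:sheaves}
0\to\cE\to p_*\Z_2\to\cI\to0,\qquad 0\to\Z_2\to\cE\to\cF\to0,
\end{equation}
where $\cE\to\cF$ sends $s$ to the function $\{ij|kl\}\mapsto s(i)+s(j)$.
\end{lemma}

\begin{proof}
The trace is onto at $y$ precisely when $G_y$ has an orbit of odd length, that is, when $y$ is not a node. The map $\cE\to\cF$ is well defined because $s$ has sum zero, and its kernel consists of the constants. If $G_y=1$, it is onto by counting dimensions. Otherwise we may assume $(1\,2)\in G_y$. Then $\cF_y$ has a single non-zero element, which is the image of the characteristic function of $\{1,2\}$.
\end{proof}

\begin{proposition}\label{prop:pf}
If $\nu=0$ and $a_1,\dots,a_4\in H^1(X;\Z_2)$ satisfy $p_!a_i=0$, then $\int_Y\Pf=0$.
\end{proposition}

\begin{proof}
As $\cI=\Z_2$, each $a_i$ comes from $H^1(Y;\cE)$. The map $a\mapsto a'$ is induced by the morphism sending $s$ to $\{i,j\}\mapsto s(i)+s(j)$, whose restriction to $\cE$ factors through $\cF\subset r_*\Z_2$. Hence each $a_i'$ is pulled back from $Z$. Since $Z'\to Z$ has degree $2$, the left-hand side of \eqref{eq:product} vanishes modulo $2$.
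\end{proof}

For $X$ oriented, let $\lambda^\pm(X)$ be the positive and negative indices of the form $(a\wedge b,c\wedge e)\mapsto\int_Xabce$ on $\Lambda^2H^1(X;\R)$.

\begin{proposition}\label{prop:nodes}
If $Y=S^4$, then $2\lambda^\mp(X)\leq\beta_2(X)\pm\sigma(X)+\nu$.
\end{proposition}

\begin{proof}
Orient all the coverings compatibly with $S^4$. As $H^1(S^4)=H^2(S^4)=0$, formula \eqref{eq:minus2} applies to all real classes of degree one. The linear map $\Lambda^2H^1(X;\R)\to H^2(Z;\R)$ defined by $a\wedge b\mapsto a'b'$ therefore multiplies the form by $-2$. Thus
\[2\lambda^\mp(X)\leq2b_2^\pm(Z)=b_2(Z)\pm\sigma(Z).\]
It remains to prove that $\sigma(Z)=\sigma(X)$ and $b_2(Z)\leq\beta_2(X)+\nu$.

We apply the $G$-signature theorem \cite{AS} to $\widetilde X$. The $3$-cycles and $4$-cycles act without fixed points, and the double transpositions are involutions with isolated fixed points. So their equivariant signatures vanish. Let $s=\sigma(\widetilde X)$, and let $t$ be the equivariant signature of a transposition. The spaces $S^4$, $X$, $Z$ are the quotients of $\widetilde X$ by $S_4$, $S_3$ and a dihedral group of order $8$, which contain $6$, $3$ and $2$ transpositions. Averaging gives
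\[0=\frac{s+6t}{24},\qquad\sigma(X)=\frac{s+3t}{6}=-\frac t2,\qquad\sigma(Z)=\frac{s+2t}{8}=-\frac t2.\]

The fiber of $p$ has one point more than the fiber of $r$, except over the nodes, where both have two points. Hence $\chi(Z)=\chi(X)-2+\nu$. The sequences \eqref{eq:sheaves} give
\[b_1(Z)\leq\beta_1(Z)=\dim H^1(S^4;\cF)\leq\dim H^1(S^4;\cE)\leq\beta_1(X)+1.\]
Since the monodromy group of $p$ is $S_4$, the space $Z$ is connected, and so
\[b_2(Z)=\chi(Z)-2+2b_1(Z)\leq\chi(X)-2+2\beta_1(X)+\nu=\beta_2(X)+\nu.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{A}}

Fix a handle decomposition of $Y$ with one $0$-handle, one $4$-handle and at least one $2$-handle. Let $Y_k$ be the union of the handles of index at most $k$, with $Y_{-1}=\emptyset$. In Step $k$ we deform $f$ into a simple $d$-fold covering over $Y_k$, keeping it fixed over $Y_{k-1}$. For $k\leq3$ we use the notation of Section \ref{sec:handle}, with
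\[V=Y\setminus\Int Y_{k-1},\qquad W=f^{-1}(V),\]
and with $C$ the union of the cores of the $k$-handles. We make $f$ a product over $C$, shrinking the handles when needed, and put $M=f^{-1}(C)$. At each step $W$ is connected, because it is the complement of a neighborhood of a subpolyhedron of $X$ of dimension at most $2$.

\medskip\noindent
\textbf{Step 0.} Here $M$ is a finite set whose signs add up to $d$. Deleting points does not change fundamental groups, so Lemma \ref{lem:tube} allows us to cancel pairs of points with opposite signs. We are left with $d$ positive points. Then $f$ is a trivial $d$-fold covering over $Y_0$, and we number its sheets.

\medskip\noindent
\textbf{Step 1.} The preimage of a core $C_i$ consists of $d$ arcs and some circles. Since the sheets over $Y_0$ are all positive, each arc has one end over each end of $C_i$. So the arcs determine a permutation of the sheets.

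Deleting graphs from $4$-manifolds does not change fundamental groups, so Lemma \ref{lem:tube} applies to any two points over $C_i$. A surgery between an arc and a circle absorbs the circle. A surgery between two arcs multiplies the permutation by a transposition. We can thus remove all the circles and make all the permutations trivial. After replacing $g$ with a map which is a homeomorphism on each arc, $f$ is a \emph{trivial} $d$-fold covering over $Y_1$.

\medskip\noindent
\textbf{Step 2.} The set $W\setminus M$ is connected, as $M$ has codimension $2$. We claim that $\pi_1(W\setminus M)\to\pi_1(V\setminus C)$ is onto. Up to homotopy, $V\setminus C$ is the $1$-handlebody $Y\setminus\Int Y_2$, and its subset $\Bd Y_1\setminus\Bd C$ is the complement of the belt circles in $\Bd Y_2$. So the inclusion of this subset is $\pi_1$-surjective. By Step 1, $f$ has a section over it, and the claim follows.

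By Lemma \ref{lem:tube} we can then assume that the preimage $F_i$ of each core $C_i\cong D^2$ is connected. It is an oriented surface, say of genus $h$, with $d$ boundary circles, each mapped to $\Bd C_i$ by an orientation-preserving homeomorphism.

Choose $h+d-1$ disjoint arcs in $\Int C_i$. Label $h+1$ of them by $(1\,2)$ and the others by $(2\,3),\dots,(d-1\ d)$. Cut $C_i\times\{1,\dots,d\}$ along the arcs and reglue according to the labels. This gives a simple covering of $C_i$ by a connected oriented surface with $d$ boundary circles and Euler characteristic $2-2h-d$. We can identify this surface with $F_i$, respecting the numbering of the boundary circles and their maps to $\Bd C_i$. Replacing $g$ by these coverings, we make $f$ a simple $d$-fold covering over $Y_2$.

\medskip\noindent
\textbf{An auxiliary covering.} For each arc $\gamma$ just chosen, prolong the $3$-ball $\gamma\times D^2$ slightly outside $Y_2$, by adding a collar to $\gamma\times S^1\subset\Bd Y_2$. We obtain disjoint labeled $3$-balls in $Y$. Cutting $Y\times\{1,\dots,d\}$ along them and regluing according to the labels, we get a simple $d$-fold covering
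\[q\colon X^*\longrightarrow Y\]
branched over a disjoint union of $2$-spheres. Over $Y_2$ it coincides with $f$, because the latter is trivial over $Y_1$. The manifold $X^*$ need not resemble $X$.

\medskip\noindent
\textbf{Step 3.} The boundary $\Bd Y_2$ contains arbitrarily many disjoint disks parallel to the core of a $2$-handle, and each of them has connected preimage. Any two systems of equally many disjoint $2$-disks in a connected $3$-manifold are ambient isotopic. So we can assume that each attaching sphere $\Bd C_j$ of a $3$-handle contains one of these disks. We also assume that $C$ is transverse to $B_q$, and that both $f$ and $q$ are products over $C$.

A branched covering of a connected manifold is connected as soon as some non-empty subset has connected preimage. Hence $f^{-1}(\Bd C_j)$ is connected. Let $M_j$ be the component of $f^{-1}(C_j)$ bounded by it; the other components are closed.

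Let $H$ be the $4$-handle and let $W'=f^{-1}(H)$. The set $H\cap\Bd Y_2$ is a punctured $3$-sphere, and its preimage is connected for the reason just given. Let $W_0'$ be the component of $W'$ containing this preimage. It contains $M_j\times\{\pm1\}$ for every $j$.

Suppose that $M$ has a closed component. Then there is a closed component $M'$ of some $f^{-1}(C_j)$ such that $M'\times\{z\}\subset W_0'$ for some $z\in\{\pm1\}$. Otherwise
\begin{equation}\label{eq:clopen}
W_0'\cup\bigcup\nolimits_j(M_j\times D^1)
\end{equation}
would be a proper open and closed subset of $W$. Join $M'\times\{z\}$ to $M_j\times\{z\}$ by a path in $W_0'$. Its image lies in the ball $H$, so Lemma \ref{lem:tube} applies and reduces the number of components of $M$. Iterating, we achieve $f^{-1}(C_j)=M_j$ for all $j$. Then the set \eqref{eq:clopen} is open and closed in $W$, hence $W'=W_0'$ is connected.

By Theorem \ref{thm:BE}, the covering $\Bd M_j\to\Bd C_j$ extends to a simple covering $u_j\colon M_j\to C_j$. By Proposition \ref{prop:adjust}, we can choose $u_j$ to be cobordant to the restriction of $q$ over $C_j$. Replacing $g$ by the maps $u_j$, we make $f$ a simple $d$-fold covering over $Y_3$.

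\medskip\noindent
\textbf{Step 4.} The manifold $W'$ is connected, and it is orientable because $f$ is orientation-true and $H$ is a ball. The restriction $u\colon\Bd W'\to\Bd H$ of $f$ is a simple $d$-fold covering. Its total space is connected, since $H\cap\Bd Y_2$ has connected preimage.

The sphere $\Bd H$ is the union of $H\cap\Bd Y_2$ and the balls $C_j\times\{\pm1\}$. Over the former, $u$ coincides with $q$. Over each of the latter, it is cobordant to $q$ relative to the boundary. Therefore $u$ is cobordant to the restriction of $q$ over $\Bd H$, which bounds the restriction of $q$ over $H$. So $[u]=0$ in $\Gamma_d$.

By Theorem \ref{thm:PZ}, $u$ extends to a simple covering $W'\to H$ satisfying (a) or (b). As $H$ is a ball, this covering is homotopic to $f|_{W'}$ relative to $\Bd W'$. Together with the covering over $Y_3$, whose branch set is non-singular, it gives the required map. \qed

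\section{Proof of Theorem \ref{B}}

We first treat all targets with $\pi_2=0$, by obstruction theory in the manner of Olum \cite{O}.

\begin{proposition}\label{prop:pi2}
Let $X$ and $Y$ be closed connected $4$-manifolds with $\pi_2(Y)=0$, let $G=\pi_1(Y)$, and let $d\geq4$. An epimorphism $\varphi\colon\pi_1(X)\to G$ is induced by a $d$-fold branched covering if and only if $\varphi^*w_1(Y)=w_1(X)$ and
\[\varphi_*[X]=\pm d\,[Y]\quad\text{in }H_4(G;\cO_Y).\]
The covering can be taken simple and satisfying \textup{(a)} or \textup{(b)}.
\end{proposition}

\begin{proof}
The conditions are clearly necessary. Conversely, by Theorem \ref{A} it suffices to realize $\varphi$ by a map of degree $d$. Changing the isomorphism of orientation systems if needed, we assume that the sign is $+$.

Let $X_\circ$ and $Y_\circ$ be the complements of open $4$-balls, with boundary spheres $s_X$ and $s_Y$. As $X_\circ$ has the homotopy type of a $3$-complex and $\pi_2(Y_\circ)=0$, some map $g\colon X_\circ\to Y_\circ$ induces $\varphi$. Embed $Y$ in a space $K$ of type $K(G,1)$. The pair $(K,Y_\circ)$ is $3$-connected and $\pi_4(K,Y_\circ)\cong A:=\pi_3(Y_\circ)$. By the Hurewicz theorem,
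\[H_4(K,Y_\circ;\cO_Y)\cong H_0(G;A\otimes\cO_Y).\]
The images of $\varphi_*[X]$ and $[Y]$ in this group are the classes of $g_*s_X$ and $s_Y$. Hence $c=g_*s_X-d\,s_Y\in A$ maps to zero.

Regard $c$ as a cochain on $X$, evaluated on its only $4$-cell. By Poincar\'e duality and the surjectivity of $\varphi$, this evaluation identifies $H^4(X;A)$ with $H_0(G;A\otimes\cO_Y)$. So $c$ is a coboundary. Modifying $g$ on the $3$-cells changes $c$ by an arbitrary coboundary, and thus we can arrange that $g_*s_X=d\,s_Y$. Then $g$ is homotopic to a map sending $\Bd X_\circ$ to $\Bd Y_\circ$ with degree $d$, and coning gives the required map.
\end{proof}

Now let $Y$ be as in Theorem \ref{B}. The manifold $Y_\circ$ is homotopy equivalent to a wedge of $m$ copies of $\RP^3$, $n$ circles and $n$ $3$-spheres, so $\pi_2(Y)=0$. The group $G$ is the free product of a free group and $m$ groups of order $2$, each generated by an orientation-reversing loop. Since $H_4(\Z_2;\Z^-)\cong\Z_2$ for the sign module $\Z^-$, evaluation of the classes $x_i^4$ is an isomorphism
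\[H_4(G;\cO_Y)\cong\Z_2^m.\]
It sends $[Y]$ to $(1,\dots,1)$. Thus the conditions of Proposition \ref{prop:pi2} are exactly \eqref{eq:B}.

For the last assertion, note that the preimages of the connected sum spheres cut a finite covering space of $Y$ into punctured copies of $S^4$, $\RP^4$ and $S^3$-bundles over $S^1$. So it is a connected sum of the same kind. A branched covering $X\to Y$ lifts to a $\pi_1$-surjective one $X\to Y'$, with $Y'$ a finite covering space, and the lift satisfies \eqref{eq:B} for its own degree. Conversely, \eqref{eq:B} depends only on the parity of $d$. So if it holds for $Y'$ we may take $d\geq4$, and compose the resulting covering with $Y'\to Y$. \qed

\section{Proof of Theorem \ref{C}}

\noindent\textbf{Part (i).} The homology of $X=\Sym^2\Sigma_g$ is torsion-free, with $H_1(X)\cong\Z^{2g}$ and $b_2(X)=\binom{2g}2+1$ \cite{Mac}. The $G$-signature theorem for the involution exchanging the factors of $\Sigma_g\times\Sigma_g$ gives $\sigma(X)=1-g$. Hence
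\[\beta_2(X)+\sigma(X)=2(g^2-g+1).\]
Identify $a\in H^1(\Sigma_g)$ with the class on $X$ that pulls back to $a\times1+1\times a$. If $\omega$ is the intersection form of $\Sigma_g$, then
\[\int_Xabce=\omega(a,b)\omega(c,e)-\omega(a,c)\omega(b,e)+\omega(a,e)\omega(b,c).\]
Let $a_1,b_1,\dots,a_g,b_g$ be a symplectic basis. On the elements $a_i\wedge b_i$, the form on $\Lambda^2H^1(X)$ has the $g\times g$ matrix with zeros on the diagonal and ones elsewhere. Its eigenvalues are $g-1$, once, and $-1$, with multiplicity $g-1$. The other basis elements span $g(g-1)$ unimodular hyperbolic planes, orthogonal to each other and to the $a_i\wedge b_i$. So, for $g\geq2$,
\begin{equation}\label{eq:sym}
\lambda^-(X)=g^2-1,\quad\text{and the form has determinant }\pm(g-1).
\end{equation}
Proposition \ref{prop:nodes} is symmetric under change of orientation, and it yields $\nu\geq2(g^2-1)-2(g^2-g+1)=2g-4$.

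\medskip\noindent
\textbf{Part (ii).} Let $p\colon X=\Sigma_2\times\RP^2\to\RP^4$ be a simple $4$-fold covering and let $w=w_1(\RP^4)$. Then $p^*w=w_1(X)$ is the generator $y$ coming from $\RP^2$. Let $a_1,\dots,a_4$ be a basis of $H^1(\Sigma_2;\Z_2)$ consisting of two orthogonal symplectic pairs $(a_1,a_2)$ and $(a_3,a_4)$. We have
\[\int_{\RP^4}p_!(a_i)\,w^3=\int_Xa_iy^3=0,\qquad\int_{\RP^4}p_!(a_ia_j)\,w^2=\int_Xa_ia_jy^2=\omega(a_i,a_j).\]
So $p_!a_i=0$ and $\Pf=w^4\neq0$. By Proposition \ref{prop:pf}, $B_p$ cannot be non-singular.

\medskip\noindent
\textbf{Part (iii).} Pinching and folding gives an orientation-true, $\pi_1$-surjective map $f_0\colon X_0=\cs_4Y\to Y$ of degree $4$. We distinguish two cases.

\smallskip\noindent
\emph{Case 1: $H^2(Y;\Z_2)\neq0$.} Choose $u,v\in H^2(Y;\Z_2)$ with $\int_Yuv=1$. Let $F\subset Y$ be a connected surface dual to $u$, and let $\ell$ be the determinant of its normal bundle. Put $X_u=S^1\times S(\ell\oplus\R)$, where $S(\cdot)$ is the unit circle bundle. The map $f_u\colon X_u\to F\subset Y$ is orientation-true and has degree $0$.

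Let $a_1,a_2\in H^1(X_u;\Z_2)$ be dual to $\{*\}\times S(\ell\oplus\R)$ and to the product of $S^1$ with a section. Then $f_{u!}(a_1a_2)=u$, and $f_{u!}a_i=0$ since $f_u$ factors through a surface. Define $X_v$, $f_v$, $a_3$, $a_4$ in the same way. The three maps combine into a map $f\colon X_0\cs X_u\cs X_v\to Y$ of degree $4$, for which $\Pf=uv$. Transfers are homotopy invariant, so Proposition \ref{prop:pf} gives the conclusion.

\smallskip\noindent
\emph{Case 2: $H^2(Y;\Z_2)=0$.} We first construct a closed oriented $4$-manifold $S$ with $b_1(S)=10$ and $\beta_2(S)=45$, such that the form on $\Lambda^2H^1(S;\Q)\cong\Q^{45}$ has determinant $\pm4$ in the basis induced by some basis $e_1,\dots,e_{10}$ of $H^1(S;\Q)$.

The graph of a hyperelliptic involution of $\Sigma_5$ projects to a sphere of square $-4$ in $\Sym^2\Sigma_5$. Let $S$ be its rational blowdown \cite{FS}, obtained by replacing its neighborhood with a rational ball whose boundary carries its fundamental group. The sphere meets the image of $\{*\}\times\Sigma_5$ once, so its meridian is null-homologous. Hence $H_1(S)\cong\Z^{10}$. The Euler characteristic drops by one, so $\beta_2(S)=45$. Rational classes of degree one can be supported away from the modified region, so their products are unchanged, and the determinant is given by \eqref{eq:sym}.

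Let $f\colon X=X_0\cs S\to Y$ be the map which collapses the summand $S$ and then applies $f_0$. Suppose that $f$ is homotopic to a simple covering $p$ with $\nu=0$. Its resolvent $Z$ is then a manifold.

The group $H^2(Y;\Z)$ is finite of odd order, so $w_1(Y)$ has an integral lift $\psi$, possibly zero. Let $R$ be the localization of $\Z[t^{\pm1}]$ at the prime ideal $(2)$. This is a discrete valuation ring with fraction field $K=\Q(t)$ and residue field $k=\Z_2(t)$. The involution $\bar t=-t^{-1}$ preserves the valuation. Let $R_\psi$, $K_\psi$, $k_\psi$ be the local systems in which a loop $\gamma$ acts by $t^{\psi(\gamma)}$. The tensor product of $R_\psi$ with its conjugate is $\cO_Y\otimes R$. By Poincar\'e duality, $h(x,y)=\int_Zx\bar y$ is a unimodular Hermitian form on the free module $H^2(Z;R_\psi)/\mathrm{torsion}$. Consequently, the Gram determinant of $h$ in any basis of $H^2(Z;K_\psi)$ has even valuation.

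We claim that $\dim H^2(Z;K_\psi)\leq45$. It is enough to bound the dimension of $H^2(Z;k_\psi)$. Specializing at $t=1$ shows that $H^2(Y;k_\psi)=0$, and so $\dim H^2(X;k_\psi)=\beta_2(S)=45$. Since $X$ contains a punctured copy of $Y$, the map $p_*=f_*$ is onto on $H_3$ with any local coefficients from $Y$. Thus $p_!$ is onto on $H^1(\,\cdot\,;k_\psi)$ and $p^*$ is injective on $H^3(\,\cdot\,;k_\psi)$.

Now tensor the sequences \eqref{eq:sheaves} with $k_\psi$. By the first sequence and the surjectivity of $p_!$, the space $H^2(Y;\cE\otimes k_\psi)$ injects into $H^2(X;k_\psi)$. The injective map $p^*$ factors through $H^3(Y;\cE\otimes k_\psi)$. So, by the second sequence, $H^2(Y;\cE\otimes k_\psi)$ maps onto $H^2(Y;\cF\otimes k_\psi)=H^2(Z;k_\psi)$. This proves the claim.

All our local systems are trivial on the summand $S$. So $e_i$ determines classes $e_i\in H^1(X;K)$ and $\hat e_i\in H^1(X;K_\psi)$ supported in that summand. These classes, their conjugates and their double products have zero transfer, because $f$ collapses $S$. By Lemma \ref{lem:product}, the $45$ products $\hat e_i'e_j'$ with $i<j$ descend to classes $z_{ij}\in H^2(Z;K_\psi)$ such that
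\[h(z_{ij},z_{lm})=-2\int_Se_ie_je_le_m.\]
Their Gram determinant is $\pm4\cdot2^{45}$. Hence they form a basis, and the determinant has the odd valuation $47$. This is a contradiction. \qed

\section{Final examples}

We first remove the assumption on the handles from the main theorem of \cite{BPZ2}.

\begin{corollary}\label{cor:sc}
Let $X$ and $Y$ be closed connected oriented PL $4$-manifolds, with $Y$ simply connected, and let $d\geq4$. There is an orientation-preserving $d$-fold branched covering $X\to Y$ if and only if the intersection lattice of $Y$, with its form multiplied by $d$, embeds isometrically in that of $X$. The covering can be taken simple and satisfying \textup{(a)} or \textup{(b)}.
\end{corollary}

\begin{proof}
By Duan--Wang \cite[Theorem 3]{DW}, such an embedding exists exactly when there is a map $X\to Y$ of degree $d$. Apply Theorem \ref{A}.
\end{proof}

For instance, $T^4$ is a branched cover of $\cs_3(S^2\times S^2)$. This case is already contained in \cite{PZ2}, contrary to the non-existence statement in \cite{PS}.

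\begin{example}
Let $N_g$ be the non-orientable surface with fundamental group $\langle c_1,\dots,c_g\mid c_1^2\cdots c_g^2\rangle$, and let $1\leq m\leq g$. Sending $c_i$ to the generator of the factor of index $\min(i,m)$ defines an epimorphism from $\pi_1(N_g\times\Sigma_h)$ onto $\pi_1(\cs_m\RP^4)$, compatible with $w_1$. The classes $\varphi^*x_i$ come from $N_g$, so their fourth powers vanish. By Theorem \ref{B}, $N_g\times\Sigma_h$ is a simple $d$-fold covering of $\cs_m\RP^4$ for every even $d\geq4$.
\end{example}

\begin{example}
Proposition \ref{prop:pi2} applies to all aspherical targets. In particular, for $d\geq4$, a closed connected oriented $X$ has a $\pi_1$-surjective $d$-fold branched covering onto $T^4$ if and only if some rank four direct summand of $H^1(X;\Z)$ has a basis with $\int_Xa_1a_2a_3a_4=d$.
\end{example}

\begin{example}\label{ex:sharp}
There are maps $T^4\to S^4$ of every degree, but a branched covering $T^4\to S^4$ has degree at least $4$ by \cite{BE1}. So Theorem \ref{A} fails for $d\leq3$.

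The assumption on $\pi_1$ cannot simply be dropped either. Compose the pinch map $T^4\cs(S^2\times S^2)\to T^4$ with an ordinary $d$-fold covering of $T^4$. A branched covering homotopic to this map would lift to one of degree $1$, that is, to a homeomorphism, which is impossible. On the other hand, let $f$ be orientation-true of degree $d>0$, and let $j$ be the index of the image of $\pi_1$. If $d\geq4j$, then $f$ is homotopic to a branched covering, by Theorem \ref{A} applied to its lift.
\end{example}

\begin{thebibliography}{99}

\bibitem{A} J.\,W.~Alexander, \textsl{Note on Riemann spaces}, Bull. Amer. Math. Soc. {\bf26} (1920), 370--372.

\bibitem{AS} M.\,F.~Atiyah and I.\,M.~Singer, \textsl{The index of elliptic operators III}, Ann. of Math. {\bf87} (1968), 546--604.

\bibitem{BPZ} V.~Bais, R.~Piergallini and D.~Zuddas, \textsl{Branched covering representation of non-orientable $4$-manifolds}, arXiv:2509.09319.

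\bibitem{BPZ2} V.~Bais, R.~Piergallini and D.~Zuddas, \textsl{Branched coverings of simply connected $4$-manifolds}, arXiv:2605.26337.

\bibitem{BE1} I.~Berstein and A.\,L.~Edmonds, \textsl{The degree and branch set of a branched covering}, Invent. Math. {\bf45} (1978), 213--220.

\bibitem{BE2} I.~Berstein and A.\,L.~Edmonds, \textsl{On the construction of branched coverings of low-dimensional manifolds}, Trans. Amer. Math. Soc. {\bf247} (1979), 87--124.

\bibitem{BP} I.~Bobtcheva and R.~Piergallini, \textsl{On $4$-dimensional $2$-handlebodies and $3$-manifolds}, J. Knot Theory Ramifications {\bf21} (2012), 1250110. See also \textsl{Covering moves and Kirby calculus}, arXiv:math/0407032, Theorem 3 and the paragraph following it.

\bibitem{DW} H.~Duan and S.~Wang, \textsl{The degrees of maps between manifolds}, Math. Z. {\bf244} (2003), 67--89.

\bibitem{E2} A.\,L.~Edmonds, \textsl{Deformation of maps to branched coverings in dimension two}, Ann. of Math. {\bf110} (1979), 113--125.

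\bibitem{E3} A.\,L.~Edmonds, \textsl{Deformation of maps to branched coverings in dimension three}, Math. Ann. {\bf245} (1979), 273--279.

\bibitem{Ep} D.\,B.\,A.~Epstein, \textsl{The degree of a map}, Proc. London Math. Soc. {\bf16} (1966), 369--383.

\bibitem{FS} R.~Fintushel and R.\,J.~Stern, \textsl{Rational blowdowns of smooth $4$-manifolds}, J. Differential Geom. {\bf46} (1997), 181--235.

\bibitem{IP} M.~Iori and R.~Piergallini, \textsl{$4$-manifolds as covers of the $4$-sphere branched over non-singular surfaces}, Geom. Topol. {\bf6} (2002), 393--401.

\bibitem{Mac} I.\,G.~Macdonald, \textsl{Symmetric products of an algebraic curve}, Topology {\bf1} (1962), 319--343.

\bibitem{O} P.~Olum, \textsl{Mappings of manifolds and the notion of degree}, Ann. of Math. {\bf58} (1953), 458--480.

\bibitem{PS} P.~Pankka and J.~Souto, \textsl{On the non-existence of certain branched covers}, arXiv:1008.1694.

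\bibitem{P} R.~Piergallini, \textsl{Four-manifolds as $4$-fold branched covers of $S^4$}, Topology {\bf34} (1995), 497--508.

\bibitem{PZ1} R.~Piergallini and D.~Zuddas, \textsl{On branched covering representation of $4$-manifolds}, J. London Math. Soc. {\bf100} (2019), 1--16.

\bibitem{PZ2} R.~Piergallini and D.~Zuddas, \textsl{Branched coverings of $\mathbb{C}\mathrm{P}^2$ and other basic $4$-manifolds}, Bull. London Math. Soc. {\bf53} (2021), 825--842.

\bibitem{R} S.~Recillas, \textsl{Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves}, Bol. Soc. Mat. Mexicana {\bf19} (1974), 9--13.

\bibitem{S} J.\,R.~Stallings, \textsl{A topological proof of Grushko's theorem on free products}, Math. Z. {\bf90} (1965), 1--8.

\end{thebibliography}
\end{document}
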